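\documentclass[12pt,letterpaper]{amsart}
\usepackage{fullpage,amssymb,amsmath,mathrsfs}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathfrak M}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sums}{\sideset{}{^*}\sum}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newenvironment{psmallmatrix}
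{\left(\begin{smallmatrix}}{\end{smallmatrix}\right)}

\begin{document}
\title{A converse theorem for GL(3) with arbitrary gamma factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a function of degree three in the Selberg class comes from a cuspidal automorphic representation of $\GL(3)$, provided its Dirichlet twists are entire and have functional equations with the expected conductors and root numbers. Neither the gamma factors nor the Euler factors are assumed to be those of local representations. The representations are constructed in the proof.
\end{abstract}

\maketitle

\section{Introduction}

Every function in the Selberg class is conjectured to be an automorphic $L$-function; see \cite{Sel} and \cite[Conjecture~6.2]{Pe}. The usual converse theorems do not decide this even when all the twists are well behaved. They begin with a representation at each place, whereas Selberg allows very general gamma factors and Euler factors. This paper removes that obstacle in degree three.

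A \emph{gamma factor} of degree $2\sum\lambda_j$ is a function
\[
\G(s)=Q_0^s\prod_{j=1}^r\Gamma(\lambda_js+\mu_j),
\qquad Q_0,\lambda_j>0,\quad \Re(\mu_j)\geq0 .
\]
The Selberg class $\mathcal S$ consists of the series $F(s)=\sum a(n)n^{-s}$ with the following properties. For some $m$, the function $(s-1)^mF(s)$ is entire of finite order. For some gamma factor $\G$, the function $\G(s)F(s)$ is a unimodular multiple of $\overline{\G(1-\bar s)F(1-\bar s)}$. Finally, $\log F(s)=\sum b(n)n^{-s}$ with $b$ supported on prime powers, and
\begin{equation}\label{axioms}
a(n)\ll_\varepsilon n^\varepsilon,\qquad b(n)\ll n^\vartheta\quad\text{for some }\vartheta<\tfrac12 .
\end{equation}
For a Dirichlet character $\chi$, put $F^\chi(s)=\sum a(n)\chi(n)n^{-s}$, and let $\tau(\chi)$ be the Gauss sum.

\begin{theorem}\label{mainthm}
Let $F\in\mathcal S$, and let $\G_+,\G_-$ be any two gamma factors of degree three. Fix an integer $N\geq1$, a unitary id\`ele class character $\omega$ of $\Q$ unramified at the primes not dividing $N$, and numbers $\epsilon_\pm$ of modulus one. Suppose that for every primitive character $\chi$ of conductor $q\geq1$ and parity $\chi(-1)=\pm1$ there is an entire function $F_\chi\in\mathcal S$ with the following properties.
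\begin{itemize}
\item[(a)] $F_\chi$ and $F^\chi$ have the same Euler factors at the primes not dividing $(q,N)$, and the bounds \eqref{axioms} hold for $F_\chi$ uniformly in $\chi$.
\item[(b)] The function $\Lambda(s,\chi)=\G_\pm(s)F_\chi(s)$ satisfies
\[
\Lambda(s,\chi)=\epsilon_\chi C_\chi^{1/2-s}\,\overline{\Lambda(1-\bar s,\chi)},
\qquad |\epsilon_\chi|=1,\quad 0<C_\chi\ll q^3 .
\]
\item[(c)] If $(q,N)=1$, then $C_\chi=q^3$ and
$\epsilon_\chi=\epsilon_\pm\,\omega(q)\chi(N)\bigl(\tau(\chi)/\sqrt q\bigr)^3$,
where $\omega(q)=\prod_{p\mid q}\omega_p(q)$.
\end{itemize}
Then $F(s)=\prod_pL(s,\Pi_p)$ for a unique cuspidal automorphic representation $\Pi$ of $\GL_3(\A_\Q)$. Its conductor is $N$ and its central character is $\omega$. The functions $\G_+(s)$ and $\G_-(s)$ are constant multiples of $N^{s/2}L(s,\Pi_\infty)$ and $N^{s/2}L(s,\Pi_\infty\otimes\operatorname{sgn})$.
\end{theorem}

\begin{remarks}\hspace{1pt}
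\begin{enumerate}
\item The hypotheses impose no relation between $\G_+$ and $\G_-$, or between these factors and $N$ or $\omega$. For the functions considered, the theorem therefore proves three standard conjectures on $\mathcal S$: the Euler product is polynomial, the conductor is an integer, and one may take every $\lambda_j$ equal to $\frac12$.

\item Conditions (a)--(c) hold for every unitary cuspidal representation of $\GL_3(\A_\Q)$ that is tempered at all places. The formula for $C_\chi$ in (c) is the one conjectured for the whole Selberg class; see \cite{KP6}. When $(q,N)>1$ the root number is unrestricted, and these twists enter only through a mean value estimate.

\item We do not classify the functions of degree three without hypotheses on their twists, and we do not treat twists with poles. We also keep the root numbers in (c). In degree two the root numbers need not be prescribed \cite{Bo,AK}. The corresponding question for $\GL(3)$, raised in \cite{AK}, is not addressed here.
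\end{enumerate}
\end{remarks}

The class $\mathcal S$ has been determined in degree less than two \cite{CG,KP1,KP2}, and in degree two for conductor one \cite{KP3}. For general conductor, the closest result to ours is that of Booker, Farmer and Lee \cite{BFL}. They obtain holomorphic modular forms from the functional equations of additive twists with an arbitrary gamma factor of degree two. In the same degree, Kaczorowski and Perelli use twists to constrain the Euler factors and other invariants \cite{KP4,KP6}, and \cite{BLZ} gives a finiteness theorem without twists. In degree three the converse theorem is due to Jacquet, Piatetski-Shapiro and Shalika \cite[Theorem~13.6]{JPSS1}. Other proofs were given by Miller and Schmid \cite{MS} and by Blomer and Leung \cite{BL}. All three assume Euler factors and gamma factors of the automorphic shape.

We take from \cite{JPSS1} the comparison of two Whittaker sums by Poisson summation. In classical terms our argument alternates Voronoi summation with additive reciprocity, a combination that also occurs in \cite{BL}. Here is the plan.

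In the Kirillov model of a representation of $\GL_2$, the Weyl element acts through the $\gamma$-factors. The relations in the group then become identities among these factors; see \cite[\S2]{JL}. Arbitrary $\gamma$-factors still define an operator, but the relations fail. We show that in degree three the global functional equations force the relations to hold.

Let $P$ be the parabolic subgroup of $\GL_3$ of type $(2,1)$. At each place $v$, the group $P(\Q_v)$ has a Kirillov representation $(\rho,\K_v)$ that depends only on $\omega_v$. The local data of $F$ define an antiunitary involution $J_v$ of $\K_v$, which plays the part of the outer automorphism $\iota$ of $\GL_3$. If $w_1\in P$ is the simple reflection, then $w_1\iota$ has order six. The main step (Proposition~\ref{prop-braid}) is to prove that
\begin{equation}\label{intro-braid}
\bigl(\rho(w_1)J_v\bigr)^6\ \text{ is a scalar}\qquad(v\nmid 2N).
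\end{equation}
This allows us to extend $\rho$ to a representation of $\GL_3(\Q_v)$.

To prove \eqref{intro-braid}, we take a large finite set $S$ of places. To a vector $f\in\bigotimes_{v\in S}\K_v$ we attach a $P(\Q)$-invariant sum $\phi_f$ with coefficients $a(n)$. On expanding horospheres the map $f\mapsto\phi_f$ is asymptotically isometric, and
\[
\phi_{Jf}\circ\iota\approx\overline{\phi_f}
\]
in mean square. The relation is only approximate, since the Euler factors outside $S$ are unknown, but a prime $p$ contributes just $O(p^{-2+\varepsilon})$ to the squared error.

A horosphere is not preserved by $w_1$, so the relation cannot be iterated as it stands. We show that the same mean squares are obtained by sampling at Hecke points, which are permuted by both $w_1$ and $\iota$. Six applications of the relation then return us to the starting point, and enlarging $S$ gives \eqref{intro-braid}. Once the local representations exist, automorphy follows by the usual method.

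\section{Preliminaries}\label{prelim}

We assume the hypotheses of Theorem~\ref{mainthm} throughout, and put $M=2N$. The condition $v\nmid M$ includes $v=\infty$. Implied constants may depend on the data of the theorem, on $\varepsilon$, and, unless we say otherwise, on the test functions involved. The letter $C$ denotes a large constant of the same kind.

Let $\psi=\bigotimes\psi_v$ be the character of $\Q\backslash\A$ with $\psi_\infty(x)=e(x)=e^{2\pi ix}$. Additive measures are self-dual. The measure $d^\times y$ is $dy/|y|$ on $\R^\times$ and gives $\Z_p^\times$ volume one. For a finite set $S\ni\infty$ of places, put $\Q_S=\prod_{v\in S}\Q_v$ and let $\Z_S$ be the ring of $S$-integers. For $0\neq y\in\Z_S$, let $y^S$ be the prime-to-$S$ part of $|y|$.

Let $F_p(s)$ be the Euler factor of $F$ at $p$. Its logarithm converges absolutely for $\Re(s)>\vartheta$, where we may assume $\vartheta\geq0$. Hence every $F^\chi$ is holomorphic and of polynomial growth for $\Re(s)\geq\frac12$. In that half-plane, deleting the Euler factors at the primes dividing $m$ changes $|F^\chi|$ by a factor $O(m^\varepsilon)$.

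\subsection{Local factors}
Let $\chi_p$ be a unitary character of $\Q_p^\times$, and write $\epsilon(\chi_p)=\epsilon(\frac12,\chi_p,\psi_p)$ for Tate's constant. If $\chi_p$ is unramified, put $F_p(\chi_p)=\sum_ja(p^j)\chi_p(p)^jp^{-j/2}$. Define
\[
\gamma_p(\chi_p)=
\begin{cases}
\chi_p(N)\,\overline{F_p(\chi_p)}/F_p(\chi_p),&\chi_p\text{ unramified},\\
\epsilon(\chi_p)^2\epsilon(\chi_p\omega_p),&\chi_p\text{ ramified},\ p\nmid M,\\
1,&\chi_p\text{ ramified},\ p\mid M.
\end{cases}
\]
If $\chi_\infty(-1)=\pm1$ and $\chi_\infty(y)=y^{it}$ for $y>0$, put
\[
\gamma_\infty(\chi_\infty)=\epsilon'_\pm N^{it}\,\overline{\G_\pm(\tfrac12+it)}\big/\G_\pm(\tfrac12+it),
\]
with unimodular constants $\epsilon'_\pm$ to be chosen. Each $\gamma_v$ has modulus one, and extends holomorphically, with polynomial growth, to a strip about the unitary characters.

A unitary id\`ele class character $\chi$ corresponds to a primitive character $\chi_0$ modulo $q$ and a real number $t$, with $\chi_p(p)=\chi_0(p)p^{-it}$ for $p\nmid q$. Let $\Sigma$ be a finite set of places containing $\infty$ and the primes dividing $Mq$. Write $F^\Sigma(\chi)$ for $F^{\chi_0}(\frac12+it)$ with the Euler factors in $\Sigma$ deleted. The product $\prod_{p\mid q}\epsilon(\chi_p)$ equals $\tau(\chi_0)q^{-1/2-it}$ times a unimodular constant depending only on the parity. For a suitable choice of $\epsilon'_\pm$, conditions (b) and (c) therefore give
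\begin{equation}\label{gfe}
F^\Sigma(\chi)=\overline{F^\Sigma(\chi)}\prod_{v\in\Sigma}\gamma_v(\chi_v)
\qquad\text{if }(q,M)=1 .
\end{equation}

\subsection{Kirillov models}
Let $G=\GL_3$, with upper triangular Borel subgroup $B=TU$. Let $P$ and $P'$ be the standard parabolic subgroups of types $(2,1)$ and $(1,2)$, and let $U_P$ be the unipotent radical of $P$. We embed $\GL_2$, with its unipotent subgroup $U_2$, in the upper left corner. Write $u_{ij}(x)$ for the elementary matrices, and put
\[
u(x_1,x_2,x_3)=u_{13}(x_3)u_{23}(x_2)u_{12}(x_1),
\qquad \theta(u(x_1,x_2,x_3))=\psi(x_1+x_2).
\]
Let $w_1,w_2,w_0$ be the permutation matrices of $(12),(23),(13)$, and put $\iota(g)=w_0\,{}^tg^{-1}w_0$. The involution $\iota$ preserves $B$. It interchanges $P$ with $P'$, $w_1$ with $w_2$, and $\theta$ with $\bar\theta$.

Fix a place $v$, which we often omit from the notation. Let $W$ be a function on $P(\Q_v)$ with $W(zug)=\omega(z)\theta(u)W(g)$ for $z$ central and $u\in U(\Q_v)$. We identify $W$ with
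\[
f_W(c,d,y)=|y|^{-1/2}\,W\begin{psmallmatrix}0&-y/c\\c&d\end{psmallmatrix},
\qquad (c,d,y)\in\Q_v^\times\times\Q_v\times\Q_v^\times .
\]
Right translation gives a unitary representation $\rho$ of $P(\Q_v)$ on $\K_v=L^2(dc\,dd\,d^\times y)$, which is irreducible by Mackey theory. The center acts by $\omega$, and
\begin{equation}\label{action}
\begin{aligned}
\rho(u(x_1,x_2,x_3))f(c,d,y)&=\psi(cx_3+dx_2)f(c,d+cx_1,y),\\
\rho(\diag(t_1,t_2,1))f(c,d,y)&=|t_1t_2|^{1/2}f(ct_1,dt_2,yt_1t_2),\\
\rho(w_1)f(c,d,y)&=\psi(-y/cd)f(d,c,-y).
\end{aligned}
\end{equation}

For a prime $p$, let $\xi_p(y)=a(p^j)p^{-j/2}$ if $\ord_p(y)=j\geq0$, and $\xi_p(y)=0$ otherwise. For $p\nmid M$ put
\[
f_p^0(c,d,y)=
\begin{cases}
\xi_p(y),&|c|=1,\ |d|\leq1,\\
\psi(-y/cd)\xi_p(y),&|c|<1,\ |d|=1,\\
0,&\text{otherwise}.
\end{cases}
\]
This vector is fixed by $P(\Z_p)$. On $\GL_2(\Q_p)$ it corresponds to the function supported on the sets $U_2\diag(p^j,1)\GL_2(\Z_p)$, $j\geq0$, with value $a(p^j)p^{-j}$ at $\diag(p^j,1)$.

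The \emph{regular part} $f_p^\reg$ is defined as follows. It equals $f_p^0$ when $|c|=1$, and vanishes unless $|c|\in\{1,p^{-1}\}$. When $|c|=p^{-1}$, it is $f_p^0$ minus its average under $d\mapsto ud$, $u\in\Z_p^\times$. Averaging under $y\mapsto uy$ would give the same function.

\subsection{The local functional equation}
Put $\hat f(c,d,\chi)=\int f(c,d,y)\chi(y)\,d^\times y$ for unitary $\chi$. Define $J=J_v$ by
\begin{equation}\label{defJ}
\widehat{Jf}(c,b,\chi)=\frac{\omega(c)\chi(c)^3}{\gamma_v(\chi)|c|^{1/2}}
\int_{\Q_v}\psi(bd/c)\,\overline{\hat f(c,d,\chi)}\,dd .
\end{equation}
We call $f$ \emph{moderate} if, for each $c$, it is Schwartz--Bruhat in $d$, smooth in $y$, and $O(\min(|y|,|y|^{-1})^\delta)$ for some $\delta>0$. At $\infty$ the bound is required after applying any polynomial in $d$, $\partial_d$ and $y\partial_y$. At a prime we require compact support in $d$ and uniform local constancy, additively in $d$ and multiplicatively in $y$. Since $\gamma_v^{-1}$ is holomorphic and of polynomial growth in a strip, $J$ preserves moderate functions. It also preserves invariance under $y\mapsto uy$ for units $u$.

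\begin{lemma}\label{lemma-J}
The operator $J$ is an antiunitary involution of $\K_v$, and $J\rho(b)=\rho(\iota b)J$ for $b\in B(\Q_v)$. If $p\nmid M$, then $Jf_p^\reg=f_p^\reg$.
\end{lemma}

\begin{proof}
The first assertion follows from Plancherel's theorem and Fourier inversion. The second follows by inserting \eqref{action} in \eqref{defJ}, using
\[
\iota u_{12}(x)=u_{23}(-x),\quad \iota u_{13}(x)=u_{13}(-x),\quad
\iota\diag(t_1,t_2,1)=t_1^{-1}\diag(t_1,t_1/t_2,1).
\]

If $|c|=1$, then $\hat f_p^\reg=\one_{\Z_p}(d)F_p(\chi)$ for unramified $\chi$, and it vanishes for other $\chi$. This function is reproduced by \eqref{defJ}. If $|c|=p^{-1}$, only characters of conductor $p$ occur. For these,
\begin{gather*}
\hat f_p^\reg(c,d,\chi)=\frac{\sqrt p}{p-1}\,\epsilon(\chi^{-1})\chi(-cd)\one_{\Z_p^\times}(d),\\
\int_{\Z_p^\times}\psi(bd/c)\bar\chi(d)\,dd=p^{-1/2}\epsilon(\chi)\chi(b/c)\one_{\Z_p^\times}(b).
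\end{gather*}
The claim now follows from $\gamma_p(\chi)=\omega(p)\epsilon(\chi)^3$ and $\epsilon(\chi)\epsilon(\chi^{-1})=\chi(-1)$.
\end{proof}

Now let $\pi$ be an irreducible unitary generic representation of $G(\Q_v)$. We use the following standard facts; see \cite{JPSS1,JPSS2,Ja} and \cite[Appendix]{RS}. The Whittaker functional, taken to be continuous if $v=\infty$, is unique up to a scalar. For some $\delta>0$ and all unitary $\chi$, the factor $L(s,\pi\otimes\chi)$ and the local zeta integrals are holomorphic for $\Re(s)>\frac12-\delta$. Consequently $f_W$ is moderate for every smooth Whittaker function $W$ of $\pi$.

With $\widetilde W(g)=W(w_0\,{}^tg^{-1})$, the local functional equation at $s=\frac12$ reads
\[
\iint\widetilde W\Bigl(\begin{psmallmatrix}y&0\\x&1\end{psmallmatrix}w_2\Bigr)\frac{\bar\chi(y)}{|y|^{1/2}}\,dx\,d^\times y
=\gamma(\tfrac12,\pi\otimes\chi,\psi)\int W\begin{psmallmatrix}y&0\\0&1\end{psmallmatrix}\frac{\chi(y)}{|y|^{1/2}}\,d^\times y .
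\]
Put $W^*=\overline{W\circ\iota}$. Apply the equation to the right translate of $W$ by $w_1$. Since $w_0w_2w_1=\iota w_1$, we obtain
\begin{equation}\label{lfe}
\gamma(\tfrac12,\pi\otimes\chi,\psi)\,\hat f_W(1,0,\chi)=\int_{\Q_v}\overline{\hat f_{W^*}(1,x,\chi)}\,dx .
\end{equation}

\section{Lemmas}

\subsection{Initial setup}
We first restate the functional equations as a summation formula.

\begin{lemma}\label{lemma-sum}
For each $v$ let $f_v$ be moderate. Suppose that $f_p$ is invariant under $y\mapsto uy$, $u\in\Z_p^\times$, for $p\mid M$, and that $f_p=f_p^0$ on $|c|=1$ for almost all $p$. Then, for each $c\in\Q^\times$,
\[
\sum_{d\in\Q}\sum_{y\in\Q^\times}\prod_v(Jf_v)(c,d,y)
=\overline{\sum_{d\in\Q}\sum_{y\in\Q^\times}\prod_vf_v(c,d,y)} .
\]
A sum over $y$ that does not converge absolutely is to be evaluated with a smooth dyadic partition of unity in the $|y|_v$.
\end{lemma}

\begin{proof}
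Choose $\Sigma$, containing $\infty$ and the primes dividing $M$, such that $c$ is a unit and $f_p(c,d,y)=\one_{\Z_p}(d)\xi_p(y)$ for $p\notin\Sigma$. The operator $J$ does not change these factors. Put $f=\bigotimes_{v\in\Sigma}f_v$. For $d\in\Z_\Sigma$, the sum over $y$ on the right is
\[
E_f(d)=\int F^\Sigma(\chi)\hat f(c,d,\chi)\,d\chi ,
\]
where $\chi$ runs over the unitary id\`ele class characters unramified outside $\Sigma$. For each compactly supported piece of $f$, this follows from Mellin inversion and a shift of contour. The resulting integrals sum absolutely because $f$ is moderate.

Only characters unramified at the primes dividing $M$ contribute. By \eqref{gfe}, \eqref{defJ} and the product formula,
\[
E_{Jf}(b)=\int_{\Q_\Sigma}\psi(bd/c)\overline{E_f(d)}\,dd .
\]
Poisson summation over $\Z_\Sigma$ completes the proof.
\end{proof}

From now on $S$ consists of $\infty$ and the primes $p\leq R$, for some $R\geq M$. Put $\K_S=\bigotimes_{v\in S}\K_v$ and $J=\bigotimes_{v\in S}J_v$. Let
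\[
\D=C_c^\infty(\Q_S^\times\times\Q_S\times\Q_S^\times),
\]
and let $\D^\un$ be the subspace of functions invariant under multiplication of $y$ by $\prod_{p\mid M}\Z_p^\times$. Both spaces are stable under $B(\Q_S)$.

For $f\in\D$, let $W$ be the function on $P(\A)$ corresponding to $f\otimes\bigotimes_{p\notin S}f_p^0$, and put
\[
\phi_f(g)=\sum_{\gamma\in U_2(\Q)\backslash\GL_2(\Q)}W(\gamma g).
\]
The sum is finite, and its nonzero terms are indexed by triples $(c,d,y)\in\Q^\times\times\Q\times\Q^\times$. The function $\phi_f$ is left $P(\Q)$-invariant. We extend it to $P(\Q_S)\times G(\A^S)$ by right invariance under $G(\Z_p)$, $p\notin S$.

Replacing every $f_p^0$ by $f_p^\reg$ gives a function $\phi_f^\reg$ on $B(\Q)\backslash B(\A)$. With the convention of Lemma~\ref{lemma-sum}, the sum $\phi^\reg_{Jf}$ is defined as well. Lemmas~\ref{lemma-J} and~\ref{lemma-sum} give
\begin{equation}\label{regdual}
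\phi^\reg_{Jf}\circ\iota=\overline{\phi^\reg_f}\qquad(f\in\D^\un).
\end{equation}

\subsection{Mean values and exponential sums}
A star restricts a sum to primitive characters or to reduced residues. We use the additive, multiplicative and hybrid large sieve inequalities \cite[Chapter~7]{IK}.

\begin{lemma}\label{lemma-moment}
For $Q,T\geq1$,
\[
\sum_{q\leq Q}\ \sums_{\chi\bmod q}\int_{-T}^T|F^\chi(\tfrac12+it)|^2\,dt\ll(QT)^{2+\varepsilon}.
\]
\end{lemma}

\begin{proof}
By (a) we may replace $F^\chi$ by $F_\chi$. By (b) and Stirling's formula, the approximate functional equation has length $Y=(QT)^{3/2+\varepsilon}$. Remove its weights by Mellin inversion, and sum trivially over the part of $n$ composed of primes dividing $N$. The hybrid large sieve then gives the bound $(Q^2T+Y)Y^\varepsilon$.
\end{proof}

\begin{lemma}\label{lemma-abscissa}
The series $\sum|a(n)|^2n^{-s}$ has abscissa of convergence $1$.
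\end{lemma}

\begin{proof}
Suppose that $\sum_{n\leq X}|a(n)|^2\ll X^{1-\eta}$ with $0<\eta\leq\frac12$. Fix $V\in C_c^\infty(\R_{>0})$ equal to $1$ on $[1,2]$. For an even primitive character of prime conductor $q\nmid N$, the functional equation gives
\[
\Bigl|\sum_n\frac{a(n)\chi(n)}{\sqrt n}V\Bigl(\frac nY\Bigr)\Bigr|
=\Bigl|\sum_n\frac{a(n)\chi(n)}{\sqrt n}V^*\Bigl(\frac{nY}{q^3}\Bigr)\Bigr| .
\]
Here $V^*$ is fixed. Its Mellin transform is holomorphic to the right of $-\frac12$ and decays rapidly on vertical lines, so $x^jV^{*(j)}(x)\ll\min(x^{1/3},x^{-2})$.

Square and sum over $\chi$ and over the primes $q\in[Q,2Q]$, where $Q\geq CY$. Orthogonality on the left, and the large sieve in dyadic ranges on the right, give
\[
Q^{2-\varepsilon}\,Y^{-1}\sum_{Y\leq n\leq2Y}|a(n)|^2\ll(Q^2+Q^3/Y)(Q^3/Y)^{-\eta}.
\]
Taking $Y=1$ shows that $\eta\leq\frac13$. Taking $Q=CY$ shows that our supposition also holds with $3\eta/2$ in place of $\eta$. Iteration gives a contradiction.
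\end{proof}

By Lemma~\ref{lemma-abscissa} and Patterson's lemma \cite[Lemma~3.1]{Pa}, there is a nondecreasing function $h\geq1$ on $\R_{>0}$ such that $h(\lambda x)/h(x)\to1$ as $x\to\infty$ for each $\lambda>0$, and
\[
Z(\sigma)=\sum_n|a(n)|^2h(n)n^{-1-\sigma}\longrightarrow\infty\qquad(\sigma\to0^+).
\]
We have $h(\lambda x)\ll\lambda^\varepsilon h(x)$ for $\lambda\geq1$. For a function $I(X)\geq0$, put
\[
\Av_\sigma I=\frac1{Z(\sigma)}\int_1^\infty I(X)h(X)X^{-\sigma}\frac{dX}X,
\qquad \Av I=\limsup_{\sigma\to0^+}\Av_\sigma I .
\]
Let $m_k(X)=X^{-1}\sum_{n\leq X,\,k\mid n}|a(n)|^2$ and $m=m_1$. Interchanging sum and integral, and using multiplicativity, we find
\begin{equation}\label{avm}
\Av_\sigma m_{p^j}(\lambda X)\ll p^{-j(1-\varepsilon)}\max(\lambda,\lambda^{-1})^\varepsilon,
\end{equation}
uniformly in $p$, $j\geq0$, $\lambda>0$ and sufficiently small $\sigma$. Since $Z(\sigma)\to\infty$, we have $\Av I=0$ whenever $I\ll X^{-\eta}$ with $\eta>0$, or $I=o(m(CX))$.

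We always write
\[
H=X^{1/3},\qquad Q=X^{2/3}.
\]
An \emph{admissible sum} is one of the form
\[
A(\alpha)=\sum_{n\neq0}a(n^S)\beta(n)V(n/X)e(n\alpha),
\]
where $V\in C_c^\infty(\R^\times)$, and $\beta$ is periodic and vanishes when $\ord_p(n)$ is large for some $p\in S$. The estimates below are uniform for $V$ in a bounded set. Define the major arcs
\[
\M(K)=\{\alpha\in\R/\Z:\ \|q\alpha\|\leq K/X\text{ for some }1\leq q\leq K\}.
\]

\begin{lemma}\label{lemma-major}
For an admissible sum and $K\geq1$, we have $\int_{\M(K)}|A(\alpha)|^2\,d\alpha\ll K^2X^\varepsilon$.
\end{lemma}

\begin{proof}
By Parseval's identity we may assume $K\leq X^{1/2}$. Separate the sign and the $S$-part of $n$, and expand $\beta$ in additive characters. This replaces $\alpha$ by fixed integer multiples of $\alpha$ plus fixed rationals, and so multiplies $K$ by a constant. We may therefore assume that
\[
A(\alpha)=\sum_{n=n^S}a(n)V(n/X)e(n\alpha).
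\]

Let $1\leq Q_1\leq K$ and $T=K/Q_1$. It suffices to treat $\alpha=r/q+z$ with $Q_1\leq q<2Q_1$, $(r,q)=1$ and $|z|\leq T/X$. For $\chi$ modulo $q$, put $\tau(\chi,n)=\sum_r\bar\chi(r)e(rn/q)$. Then
\[
\sums_{r\bmod q}|A(r/q+z)|^2=\frac1{\varphi(q)}\sum_{\chi\bmod q}
\Bigl|\sum_{n=n^S}a(n)\tau(\chi,n)V(n/X)e(nz)\Bigr|^2 .
\]
Let $D_\chi(s)=\sum_{n=n^S}a(n)\tau(\chi,n)n^{-s}$, and let $\chi^*$ induce $\chi$. Separating the part of $n$ dividing $q^\infty$, and using $|\tau(\chi,n)|^2\leq q\,(q,n)$, we get
\[
D_\chi(\tfrac12+it)\ll q^{1/2+\varepsilon}|F^{\chi^*}(\tfrac12+it)| .
\]
The Mellin transform of $V(x)e(zXx)$ is negligible for $|t|>TX^\varepsilon$. Up to a negligible error, the sum over $n$ is therefore
\[
X^{1/2}\int_0^\infty\frac{V(x)}{\sqrt x}\,e(zXx)
\Bigl(\frac1{2\pi}\int_{|t|\leq TX^\varepsilon}D_\chi(\tfrac12+it)(Xx)^{it}\,dt\Bigr)dx .
\]
By Plancherel's theorem in $z$, and then in $\log x$, the integral of its squared modulus over $z$ is $\ll\int_{|t|\leq TX^\varepsilon}|D_\chi(\frac12+it)|^2dt$.

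A primitive character of conductor about $Q_2$ arises from $O(Q_1/Q_2)$ moduli $q$. By Lemma~\ref{lemma-moment}, such characters contribute $\ll X^\varepsilon(Q_1/Q_2)(Q_2T)^2\ll K^2X^\varepsilon$. Now sum over dyadic $Q_1$ and $Q_2$.
\end{proof}

\begin{lemma}\label{lemma-farey}
Let $A_1,A_2$ be admissible sums, $V_0\in C_c^\infty(\R_{>0})$, and $\beta_0$ a periodic function on $\Z$. Let $\beta_0^\flat$ be the mean value of $\beta_0(c)\varphi(c)/c$. Then
\[
\frac1Q\sum_{c\geq1}\frac{\beta_0(c)}cV_0\Bigl(\frac cQ\Bigr)\sums_{r\bmod c}(A_1\bar A_2)\Bigl(\frac rc\Bigr)
=\beta_0^\flat\int_0^\infty V_0\int_0^1A_1\bar A_2+O(X^{11/12+\varepsilon}).
\]
\end{lemma}

\begin{proof}
Choose an even Schwartz function $\kappa$ whose Fourier transform is $1$ on $[-C,C]$. Convolution with $X\kappa(X\,\cdot)$ fixes $A_1\bar A_2$. The left side is thus $\int_0^1A_1\bar A_2\,\mathbf k$, where
\[
\mathbf k(\alpha)=\frac1H\sum_{(c,r)=1}\beta_0(c)\,k\Bigl(\frac cQ,H(c\alpha-r)\Bigr),
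\qquad k(x,x')=\frac{V_0(x)}x\kappa\Bigl(\frac{x'}x\Bigr).
\]
The function $k$ is Schwartz, with integral $\int V_0$. It is summed over the primitive vectors of a lattice of covolume $1/H$. A disc of radius $\varrho$ about the origin contains $O(H\varrho^2+1)$ such vectors, so $\mathbf k\ll1$.

Suppose that $\alpha\notin\M(H^{5/4})$. The shortest nonzero lattice vector then has length $\lambda$ with $H^{-3/4}\leq\lambda\ll H^{-1/2}$. Detect $(c,r)=1$ by M\"obius inversion. A common divisor $g\leq1/\lambda$ gives a lattice sum equal to its expected value plus $O(1/g\lambda)$. The larger $g$ contribute $O(1/\lambda)$ in all. Hence
\[
\mathbf k(\alpha)=\beta_0^\flat\int V_0+O(H^{-1/4}\log X).
\]
Finally, $\int_0^1|A_1A_2|\ll X^{1+\varepsilon}$, and $\M(H^{5/4})$ contributes $O(X^{5/6+\varepsilon})$ by Lemma~\ref{lemma-major}.
\end{proof}

\subsection{Mean squares on horospheres}
Write $[U]=U(\Q)\backslash U(\A)$ and $[U_P]=U_P(\Q)\backslash U_P(\A)$, each with its invariant probability measure. Put
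\[
\nu_f(g)=\int_{[U_P]}|\phi_f(ug)|^2\,du .
\]

\begin{lemma}\label{lemma-nu}
Let $f\in\D$, $g\in\GL_2(\R)$ and $X=|\det g|^{-1}$. Then $\nu_f(g)\ll(1+X)^\varepsilon$, uniformly in $g$.
\end{lemma}

\begin{proof}
We may assume $\det g>0$. By Parseval's identity, $\nu_f(g)$ is the sum, over bottom rows $(c,d)$, of the squared modulus of the corresponding part of $\phi_f(g)$. A contributing row is a primitive integer vector times a scalar from a finite set. We index the primitive vectors by $\gamma\in U_2(\Z)\backslash\SL_2(\Z)$. The bottom row of $\gamma g$ must have length $\asymp1$, and the determinant $y$ must have size $\asymp X$ and bounded denominator. This proves the lemma for bounded $X$.

Let $X$ be large. For a contributing $\gamma$ we have $\gamma g=u_{12}(\alpha_\gamma)\diag(1/X,1)g_\gamma$, with $0\leq\alpha_\gamma<1$ and $g_\gamma$ in a fixed compact set. Therefore
\[
\nu_f(g)\ll X^{-2}\sum_\gamma|A_\gamma(\alpha_\gamma/M_1)|^2,
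\]
where $M_1$ is a fixed integer and the $A_\gamma$ form a bounded family of admissible sums. Applying Fourier inversion to their smooth weights, we obtain, for any fixed $k$,
\[
\nu_f(g)\ll X^{-1}\sum_A\int_\R|A(\alpha/M_1)|^2\sum_\gamma(1+X|\alpha-\alpha_\gamma|)^{-k}\,d\alpha ,
\]
with $A$ in a fixed finite set of admissible sums.

The points $\gamma g\cdot i$ have real part $\alpha_\gamma$ and imaginary part $\asymp1/X$. Let $Y\geq\sqrt3/2$ be the largest imaginary part in their $\SL_2(\Z)$-orbit. A hyperbolic unit disc contains $O(Y)$ points of the orbit, so the last sum over $\gamma$ is $O(Y)$.

If a matrix with bottom row $(q,-r)$ carries $\gamma g\cdot i$ to height $Y$, then $q\neq0$ and
\[
(q\alpha_\gamma-r)^2+q^2X^{-2}\ll(XY)^{-1}.
\]
Thus, up to a negligible error, $\alpha/M_1$ is confined to $\M(X^\varepsilon\sqrt{X/Y})$. Lemma~\ref{lemma-major} gives $\nu_f(g)\ll X^{-1}\cdot Y\cdot X^{1+\varepsilon}/Y$.
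\end{proof}

Put $a_H=\diag(H^{-1},1,H)\in G(\R)$. For a function $\Phi$ on $B(\Q)\backslash B(\A)$, define
\[
\|\Phi\|_X^2=\int_{(\widehat\Z^\times)^2}\int_{[U]}
\bigl|\Phi\bigl(u\diag(t_1^{-1},1,t_2)a_H\bigr)\bigr|^2du\,dt_1\,dt_2,
\qquad \|\Phi\|^2=\Av\|\Phi\|_X^2 .
\]
These seminorms are invariant under $\iota$. On $\K_S$ we use the rescaled norm
\[
\|f\|_S^2=\|f\|_{L^2}^2\prod_{p\notin S}(1-p^{-2})\prod_{p\in S}\Bigl(\sum_{j\geq0}\frac{|a(p^j)|^2}{p^j}\Bigr)^{-1}.
\]

\begin{lemma}\label{lemma-isometry}
For $f\in\D$ we have
\[
\|\phi_f\|=\|f\|_S,\qquad \|\phi_f-\phi_f^\reg\|\ll R^{-1/3}\|f\|_S .
\]
The implied constant is independent of $f$ and $R$.
\end{lemma}

\begin{proof}
Apply Parseval's identity in $x_3$ and $x_2$, and unfold the sum over $d$ against the integral in $x_1$. Integrating over the components of $d$ outside $S$, we find that $\int_{[U]}|\phi_f(ua_H)|^2du$ equals
\begin{equation}\label{parseval}
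\frac1Q\sum_{0\neq c\in\Z_S}\int_{\Q_S}\frac1{c^S}\sums_{r\bmod c^S}
\Bigl|\sum_{0\neq y\in\Z_S}\frac{a(y^S)}{\sqrt{y^S}}\,
f\Bigl(\frac cQ,d,\frac yX\Bigr)e\Bigl(\frac{ry}{c^S}\Bigr)\Bigr|^2dd .
\end{equation}
Here division by $Q$ and $X$ affects only the real components, and $y$ is read modulo $c^S$ in the exponential.

After clearing the bounded denominator of $y$ and permuting the residues $r$, the inner sum is $X^{-1/2}A(r/c^S)$ with $A$ admissible. Fix the sign and the $S$-part of $c$. Then $A$ depends periodically on $c^S$ and smoothly on $c/Q$, and we separate the latter variable by a Fourier expansion. By Lemma~\ref{lemma-farey}, \eqref{parseval} equals
\[
\prod_{p\notin S}(1-p^{-2})\iint_{\Q_S^2}\ \sum_{0\neq y\in\Z_S}\frac{|a(y^S)|^2}{y^S}
\Bigl|f\Bigl(c,d,\frac yX\Bigr)\Bigr|^2dc\,dd+O(X^{-1/12+\varepsilon}).
\]
The integral over $t_1,t_2$ averages $y$ over the units at the finite places of $S$. In the integral defining $\Av_\sigma$, the terms with $y^S=n$ therefore contribute
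\[
\prod_{p\notin S}(1-p^{-2})\,\bigl(\|f\|_{L^2}^2+o(1)\bigr)|a(n)|^2h(n)n^{-1-\sigma}
\qquad(n\to\infty,\ \sigma\to0).
\]
By multiplicativity and the properties of $h$, the ratio of $Z(\sigma)$ to its subseries over $n=n^S$ tends to $\prod_{p\in S}\sum_j|a(p^j)|^2p^{-j}$. This proves the first assertion.

Passing to the regular parts applies commuting orthogonal projections to the terms of \eqref{parseval}, one for each $p\notin S$. Hence
\[
\|\phi_f-\phi_f^\reg\|_X^2\leq\sum_{p\notin S}(I_p'+I_p'').
\]
Here $I_p'$ is the contribution of the terms with $p^2\mid c$. The quantity $I_p''$ is the contribution of the terms with $c^S=pc'$, $p\nmid c'$, after the inner sum has been averaged over $r$ modulo $p$. This average replaces $e(ry/c^S)$ by $\beta_p(y)e(r'y/c')$, where $\beta_p(y)=1$ if $p\mid y$ and $\beta_p(y)=-1/(p-1)$ otherwise.

For fixed $p$, we repeat the preceding calculation. For $I'_p$ we impose $p^2\mid c$, and for $I''_p$ we use the moduli $c'\asymp Q/p$. The result is
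\[
\Av I_p'\ll p^{-2}\|f\|_S^2,\qquad
\Av I_p''\ll\frac1p\Bigl(\frac1{p^2}+\sum_{j\geq1}\frac{|a(p^j)|^2}{p^j}\Bigr)\|f\|_S^2,
\]
with absolute constants. The sum of these bounds over $p>R$ is $O(R^{-2/3}\|f\|_S^2)$.

It remains to justify summing over infinitely many $p$, and for this the constants may depend on $f$. The fractions in $I'_p$ and $I''_p$ are $\gg p^2/Q^2$ apart, and the terms with $p\mid y$ form a sum of length $O(X/p)$. The large sieve gives
\begin{align*}
I_p'&\ll(p^{-2}+H^{-1})\,m(CX),\\
I_p''&\ll(p^{-1}+H^{-1})\,m_p(CX)+\bigl(p^{-3}+(pH)^{-1}\bigr)m(CX).
\end{align*}
Also $I'_p=0$ unless $p\ll H$, and $I''_p=0$ unless $p\ll Q$. There are $O(H/\log H)$ primes $p\ll H$. The terms involving $H$ therefore sum to $O(m(CX)/\log H+X^\varepsilon/H)$, and $\Av$ of this is zero. By \eqref{avm}, we get $\Av\sum_{p>R_1}(I_p'+I_p'')\ll R_1^{-1/2}$, which tends to zero as $R_1\to\infty$.
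\end{proof}

\begin{lemma}\label{lemma-dual}
For $f,f'\in\D^\un$,
\[
\bigl\|\phi_f-\overline{\phi_{f'}\circ\iota}\bigr\|\leq\|f'-Jf\|_S+O\bigl(R^{-1/3}\|f\|_S\bigr).
\]
The implied constant is independent of $f$, $f'$ and $R$.
\end{lemma}

\begin{proof}
Let $r$ run over $2^\Z\times\prod_{p\in S}p^\Z\subset\Q_S^\times$, and put $\langle r\rangle=\prod_{v\in S}\max(|r|_v,|r|_v^{-1})$. The function $Jf$ is compactly supported in $c$, and is moderate uniformly in $c$, as are its derivatives in $c$. Partitions of unity in $y$ and in the real component of $d$ give
\[
Jf(c,d,y)=\sum_r\sum_{j\in\Z}\langle r\rangle^{-\delta}(1+|j|)^{-2}f_{r,j}(c,d-j,y/r),
\]
where $\delta>0$ and the $f_{r,j}$ lie in a bounded subset of $\D^\un$. Let $\Phi_{r,j}$ be the regular sum attached to $f_{r,j}(c,d-j,y/r)$. We claim that
\begin{equation}\label{shift}
\|\Phi_{r,j}\|_X^2\ll X^\varepsilon
\qquad\text{and}\qquad
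\|\Phi_{r,j}\|_X^2\ll\Bigl(1+\frac{|r|_S}H\Bigr)m(C|r|_SX),
\end{equation}
uniformly in $r$ and $j$.

The translation in $d$ does not affect \eqref{parseval}. Multiplying $y$ by an $S$-unit moves the dilation to the real place, so that the inner sum has length $\asymp|r|_SX$. The large sieve now gives the second bound. In the regular part of \eqref{parseval}, $q=c^S$ is squarefree, and the normalized sum over residues becomes $\varphi(q)^{-1}$ times a sum over the primitive characters modulo $q$. Expanding in characters at $S$ and using Mellin inversion on the critical line, we bound it by
\[
Q^{-2+\varepsilon}\sum_{q\leq CQ}\ \sums_{\chi\bmod q}\int_\R|F^\chi(\tfrac12+it)|^2\frac{dt}{(1+|t|)^4}.
\]
Lemma~\ref{lemma-moment} gives the first bound.

Let $f^{(k)}\in\D^\un$ be the partial sum over $\langle r\rangle,|j|\leq k$. In the remaining terms, use the first bound of \eqref{shift} if $\langle r\rangle>H$. Otherwise use the second, together with \eqref{avm}. Minkowski's inequality shows that $\|\phi^\reg_{Jf}-\phi^\reg_{f^{(k)}}\|\to0$ as $k\to\infty$. Also $f^{(k)}\to Jf$ in $\K_S$. By \eqref{regdual} and Lemma~\ref{lemma-isometry},
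\[
\limsup_{k\to\infty}\bigl\|\phi_f-\overline{\phi_{f^{(k)}}\circ\iota}\bigr\|\ll R^{-1/3}\|f\|_S .
\]
Since $\|\phi_{f'}-\phi_{f^{(k)}}\|=\|f'-f^{(k)}\|_S$, the lemma follows.
\end{proof}

The coordinates $x_1,x_2$ map $[U]$ to $\Q\backslash\A$, and hence to $\R/M_1\Z$ for any integer $M_1\geq1$.

\begin{lemma}\label{lemma-thin}
Let $f\in\D^\un$ and fix $M_1$. For each $X$, let $E_X\subset\R/M_1\Z$ have measure $O(H^{-1/2})$. Let $I(X)$ be the contribution to $\|\phi_f\|_X^2$ of the points with $x_1\in E_X$ or $x_2\in E_X$. Then $\Av I=0$. The same holds for $\phi_f\circ\iota$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma-nu}, the points with $x_1\in E_X$ contribute $O(H^{-1/2+\varepsilon})$. Since $\iota$ sends $(x_1,x_2)$ to $(-x_2,-x_1)$, the same bound holds on $x_2\in E_X$ for any function $\overline{\phi_{f'}\circ\iota}$. It is therefore enough to approximate $\phi_f$ by such functions in the seminorm $\|\cdot\|$. We may enlarge $S$ for this purpose.

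Let $R'>R$, with corresponding set $S'$. Let $f_k$ be the tensor product of $f$ with the functions $f_p^0$, $p\in S'\setminus S$, each restricted to $\ord_p(c),\ord_p(y)<k$. This is a test function for $S'$. Applying the large sieve to \eqref{parseval} gives
\[
\|\phi_f-\phi_{f_k}\|_X^2\ll\sum_{p\in S'\setminus S}\bigl((p^{-k}+H^{-1})m(CX)+m_{p^k}(CX)\bigr).
\]
Hence $\|\phi_f-\phi_{f_k}\|\to0$, and $\|f_k\|_{S'}\to\|f\|_S$. Lemma~\ref{lemma-dual} for $S'$ now approximates $\phi_f$ to within $O(R'^{-1/3}\|f\|_S)$, and $R'$ is arbitrary. The last assertion follows by symmetry.
\end{proof}

\subsection{Hecke points}
We need an elementary equidistribution statement on the Heisenberg nilmanifold.

\begin{lemma}\label{lemma-nil}
Fix a smooth function $k$ of mean $1$ on $U(\Z)\backslash U(\R)$. Let $H$ be large, and let $\mathcal P_1,\mathcal P_2$ be sets of $\gg H/\log H$ integers in $[H,2H]$. There is a set $E\subset\R/\Z$ of measure $O(H^{-1/2})$ such that
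\[
\frac1{|\mathcal P_1||\mathcal P_2|}\sum_{\ell_1\in\mathcal P_1}\sum_{\ell_2\in\mathcal P_2}
k\bigl(u(\ell_1x_1,\ell_2x_2,\ell_1\ell_2x_3)\bigr)=1+O\Bigl(\frac1{\log H}\Bigr)
\]
whenever $x_1,x_2\notin E$.
\end{lemma}

\begin{proof}
Put $L=\log H$, and expand
\[
k(u(x_1,x_2,x_3))=\sum_{n,l\in\Z}k_{n,l}(x_1)e(nx_3+lx_2).
\]
The operators $\partial_3$ and $\partial_2+x_1\partial_3$ are left invariant, so $k_{n,l}(x_1)$ decays rapidly in $|n|+|nx_1+l|$. We may therefore restrict to $|n|,|nx_1+l|\leq L$.

The terms with $n=0$ form a smooth function of mean $1$ on $(\R/\Z)^2$. Put into $E$ every $x$ for which the average of $e(j\ell x)$ over $\ell\in\mathcal P_1$, or over $\ell\in\mathcal P_2$, exceeds $H^{-1/8}$ in modulus for some $0<|j|\leq L$. By Parseval's identity these $x$ have measure $O(H^{-3/4}L^2)$. Outside this set, the terms with $n=0$ contribute $1+O(1/L)$.

Put into $E$ also every $x$ with $\|qx\|\leq H^{-4/5}$ for some $1\leq q\leq H^{1/5}$. These have measure $O(H^{-3/5})$. Fix $n\neq0$. Apply Cauchy's inequality in $(\ell_1,l)$, and then the large sieve to the sum over $\ell_2$ at the points $n\ell_1x_3+lx_2$. The contribution of $n$ is $\ll L^3(\Delta/H)^{1/2}$, where $\Delta$ is the number of integer points $(j,l,r)$ in the body
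\[
|j|\leq LH,\qquad|jx_1+l|\leq2L,\qquad|jx_3+lx_2+r|\leq1/H .
\]
It suffices to show that $\Delta\leq H^{9/10}$. Suppose not. The body is symmetric and convex, of volume $O(L^2)$. If its integer points spanned $\R^3$, there would be $O(L^2)$ of them. So they span a line or a plane.

In the case of a line, a generator satisfies $j\ll LH^{1/10}$ and $jx_1+l\ll LH^{-9/10}$. We have $j\neq0$, since otherwise $l=r=0$. Thus $x_1\in E$.

In the case of a plane, let $n_1j+n_2l+n_3r$ be a primitive integral form vanishing on it. The section of the body by the plane has area $\gg\Delta|(n_1,n_2,n_3)|$. Comparison with the volume shows that the form is $O(L^2/\Delta)$ on the whole body. Expressing the form in terms of the three forms defining the body, we get
\[
n_3\ll L^2H^{1/10},\qquad n_2-n_3x_2\ll LH^{-9/10}.
\]
We have $n_3\neq0$, since otherwise $n_2=0$ and then $n_1=0$. Thus $x_2\in E$. Both cases are excluded by hypothesis.
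\end{proof}

For distinct primes $\ell_1,\ell_2\notin S$, a \emph{Hecke point} is an element of
\[
G(\Z_{\ell_1})\diag(\ell_1,1,1)G(\Z_{\ell_1})/G(\Z_{\ell_1})\ \times\
G(\Z_{\ell_2})\diag(1,1,\ell_2^{-1})G(\Z_{\ell_2})/G(\Z_{\ell_2}).
\]
We give it trivial components at all other places. Fix a small $\delta>0$. For large $X$, let $I_\delta(\Phi;X)$ be the mean of $|\Phi|^2$ over the Hecke points, averaged over the ordered pairs of distinct primes $\ell_1,\ell_2\in[H,(1+\delta)H]$. For small $X$ set it equal to zero. Put
\[
\|\Phi\|_{(\delta)}^2=\Av I_\delta(\Phi;X).
\]
The measure defining $I_\delta$ is invariant under left multiplication by $w_1$ at the places outside $S$. It is also invariant under $\iota$, which interchanges the roles of $\ell_1$ and $\ell_2$.

\begin{lemma}\label{lemma-hecke}
Let $\Phi=\phi_f-\overline{\phi_{f'}\circ\iota}$, with $f,f'\in\D^\un$. Then $\|\Phi\|_{(\delta)}=\|\Phi\|+O(\delta)$.
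\end{lemma}

\begin{proof}
At $\ell_1$, the Hecke points form three $U(\Z_{\ell_1})$-orbits, of sizes $\ell_1^2,\ell_1,1$. They are represented by the permutations of $\diag(\ell_1,1,1)$, and this matrix itself lies in the largest orbit. The description at $\ell_2$ follows by applying $\iota$. Call a point \emph{generic} if it lies in the largest orbit at both places.

The nongeneric points have total measure $O(1/H)$. For any Hecke point $g$, the frequencies $(c,d)$ of $\phi_f(ug)$ along $U_P$ are bounded at $S$ and integral outside $S\cup\{\ell_1,\ell_2\}$. So only $O(1)$ of them give any one character of $U_P(\Z_{\ell_1}\times\Z_{\ell_2})$. The mean of $|\phi_f|^2$ over the orbit of $g$ under this group is therefore $O(\nu_f(g))$. Using $B(\A)=B(\Q)B(\R)B(\widehat\Z)$ and Lemma~\ref{lemma-nu}, we have $\nu_f(g)\ll X^\varepsilon$. The same argument applies to $\phi_{f'}\circ\iota$. Thus the nongeneric points contribute $O(X^\varepsilon/H)$ and may be ignored.

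Choose $M_1$, composed of primes in $S$, such that $\Phi$ is right invariant under the elements of $B(\widehat\Z)$ congruent to $1$ modulo $M_1$. Let $\Gamma=u(M_1\Z,M_1\Z,M_1^2\Z)$ and $a_\ell=\diag(\ell_1^{-1},1,\ell_2)$. Left multiplication by a suitable $a_\ell\gamma\in B(\Q)$, with $\gamma\in\Gamma$, makes a generic point integral outside $S$. Its real component becomes $a_\ell\gamma$, and its components at the finite places of $S$ may be taken to be $a_\ell$. The real points so obtained are
\[
\lambda a_\ell,\qquad\lambda\in\Gamma\backslash a_\ell\Gamma a_\ell^{-1},
\]
each occurring once.

By the prime number theorem in progressions, $(\ell_1,\ell_2)$ is equidistributed among the pairs of reduced classes modulo $M_1$. This reproduces the integral over $t_1,t_2$ in $\|\cdot\|_X$. We fix the two classes, absorb the finite components into $f$ and $f'$, and regard $\Phi$ as a function on $\Gamma\backslash B(\R)$.

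Let $\kappa\geq0$ be a smooth function on $U(\R)$ supported within distance $\delta$ of $1$. Normalize it so that $k(u)=\sum_{\gamma\in\Gamma}\kappa(\gamma u)$ has mean $1$. By unfolding,
\begin{equation}\label{smoothed}
\int_{\Gamma\backslash U(\R)}|\Phi(ua_H)|^2\,k(a_\ell^{-1}ua_\ell)\,du
\end{equation}
is an average of $|\Phi(\lambda a_\ell b)|^2$ over $\lambda$ and over elements $b\in B(\R)$ within $O(\delta)$ of $1$. For such $b$, Sobolev's inequality gives
\[
|\Phi(gb)-\Phi(g)|^2\ll\delta^2\sum_{\mathscr X}\int_\Omega|\mathscr X\Phi(gb')|^2\,db' .
\]
Here $\Omega$ is a fixed compact neighborhood of $1$ in $B(\R)$, and $\mathscr X$ runs over a fixed finite set of left invariant differential operators.

Take $g=\lambda a_\ell$ and average over $\lambda$. The sets $\lambda a_\ell\Omega$ have bounded overlap. The derivatives of $\Phi$, and their bounded translates, are functions of the same form as $\Phi$, with test functions in a bounded set. By \eqref{parseval} and the large sieve, the average is $O(\delta^2m(CX))$. Hence the root mean square of $\Phi$ on the points $\lambda a_\ell$ differs from the square root of \eqref{smoothed} by $O(\delta\, m(CX)^{1/2})$.

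Finally, average \eqref{smoothed} over $\ell_1,\ell_2$, with $\delta$ fixed. We have
\[
a_\ell^{-1}u(x_1,x_2,x_3)a_\ell=u(\ell_1x_1,\ell_2x_2,\ell_1\ell_2x_3).
\]
The averaged kernel is bounded. By Lemma~\ref{lemma-nil}, rescaled by $M_1$, it is $1+o(1)$ unless $x_1$ or $x_2$ lies in a set of measure $O(H^{-1/2})$. Omitting the pairs with $\ell_1=\ell_2$ does not affect this. By Lemma~\ref{lemma-thin}, the exceptional points contribute nothing to $\Av$. The lemma follows from \eqref{avm}.
\end{proof}

\section{Proof of Theorem~\ref{mainthm}}

\subsection{The braid relation}
For $\eta>0$, an \emph{$\eta$-chain} at $v$ is a sequence $f_0,f_0',\dots,f_5,f_5',f_6$ in $C_c^\infty((\Q_v^\times)^3)$ such that
\[
\|f_0\|_{L^2}=1,\qquad\|f_i'-Jf_i\|_{L^2}\leq\eta,\qquad f_{i+1}=\rho(w_1)f_i' .
\]
The space $C_c^\infty((\Q_v^\times)^3)$ is dense in $\K_v$ and stable under $\rho(w_1)$. So every unit vector in it begins an $\eta$-chain. At the primes dividing $M$, we need a chain that involves no ramified characters of $y$.

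\begin{lemma}\label{lemma-bad}
Let $p\mid M$ and $\eta>0$. There is an $\eta$-chain at $p$ all of whose members are invariant under $y\mapsto uy$, $u\in\Z_p^\times$.
\end{lemma}

\begin{proof}
Let $j$ be large and even. Take a unitary character $\chi_0=\chi_1$ of $\Q_p^\times$ of conductor $p^j$, and put $\chi_2=\omega_p\chi_0^{-2}$. Each of the three has conductor exponent $j$ or $j-1$. We read their indices modulo $3$. Say that a function has type $i$ if it has the form
\[
\chi_i(c)\chi_{i+1}(d)\,\one(\ord_pc=j_1)\,\one(\ord_pd=j_2)\,\varrho(\ord_py+3j/2)
\]
up to a scalar, where $j_1,j_2=-j+O(1)$ and $\varrho\in\ell^2(\Z)$.

For such a function, the integral in \eqref{defJ} is a Gauss sum. It vanishes unless $\ord_p(b)+j_2-j_1$ is minus the conductor exponent of $\chi_{i+1}$, and it is then proportional to $\chi_{i+1}(b/c)$. Hence the image under $J$ is a multiple of
\[
\chi_{i+2}(c)\chi_{i+1}(b)\,\one(\ord_pc=j_1)\,\one(\ord_pb=j_3)\,\varrho'(\ord_py+3j/2),
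\]
with $j_3=-j+O(1)$. Since $3j_1+3j/2=-3j/2+O(1)$, the sequence $\varrho'$ is a bounded translate of the image of $\varrho$ under an antiunitary operator independent of $j$.

Start with a unit vector of type $0$ for which $\varrho$ is supported at $0$. At each step, truncate $\varrho'$ to a finite interval, with an error at most $\eta$. The six intervals can be chosen independently of $j$. On the support of each truncated function we have $\ord_p(y/cb)=j/2+O_\eta(1)\geq0$, once $j$ is large. The phase in the formula for $\rho(w_1)$ is then trivial, and $\rho(w_1)$ produces a function of type $i+1$.
\end{proof}

\begin{proposition}\label{prop-braid}
For every $v\nmid M$, the operator $\mathscr B_v=(\rho(w_1)J_v)^6$ is a scalar.
\end{proposition}

\begin{proof}
Fix a unit vector $f\in C_c^\infty((\Q_v^\times)^3)$, and take $R$ so large that $v\in S$. Choose an $\eta$-chain at every place of $S$. At $v$ let it begin with $f$, and at the primes dividing $M$ take it from Lemma~\ref{lemma-bad}. Denote the tensor products by $f_i,f_i'\in\D^\un$.

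Let $g$ be a Hecke point. Since $w_1\in P(\Q)$, we have
\[
\phi_{f_{i+1}}(w_1\iota(g))=\phi_{f_i'}(\iota(g)),
\]
where $w_1$ acts on the components outside $S$. The map $g\mapsto w_1\iota(g)$ preserves the measure on Hecke points. Its sixth power is multiplication by $(w_1w_2)^3=1$. The triangle inequality therefore gives
\[
\|\phi_{f_6}-\phi_{f_0}\|_{(\delta)}\leq\sum_{i=0}^5\bigl\|\phi_{f_i}-\overline{\phi_{f_i'}\circ\iota}\bigr\|_{(\delta)} .
\]
Let $\delta\to0$, and apply Lemmas~\ref{lemma-hecke}, \ref{lemma-isometry} and~\ref{lemma-dual}. After cancelling the constant relating $\|\cdot\|_S$ to the $L^2$ norm, we obtain
\[
\|f_6-f_0\|_{L^2}\leq O(R^{-1/3})+O_R(\eta).
\]
The first constant is independent of $R$, and both are independent of the chains.

On the other hand, $f_6$ is within $O_R(\eta)$ of $\bigl(\bigotimes_{v'\in S}\mathscr B_{v'}\bigr)f_0$. The vector $f_0$ is a tensor product of unit vectors, and each $\mathscr B_{v'}$ is unitary. Hence
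\[
|\langle\mathscr B_vf,f\rangle|\geq1-O(R^{-1/3})-O_R(\eta).
\]
Let $\eta\to0$, and then $R\to\infty$. It follows that $f$ is an eigenvector of $\mathscr B_v$. This holds throughout a dense subspace, so $\mathscr B_v$ is a scalar.
\end{proof}

\subsection{The local representations}
Euler factors will be identified by the following observation.

\begin{lemma}\label{lemma-rigid}
Let $E(s)=\exp\sum_{n\geq2}c_nn^{-s}$, where the series converges absolutely for $\Re(s)=\frac12$. Suppose that $E(\frac12+it)/\overline{E(\frac12+it)}=\lambda Y^{it}$ for all real $t$, with $Y>0$. Then $E=1$ and $\lambda=Y=1$.
\end{lemma}

\begin{proof}
The continuous function $2\Im\sum c_nn^{-1/2-it}-t\log Y$ is constant. Its first term is bounded, so $Y=1$. Comparing coefficients of $n^{-it}$ gives $c_n=0$ for all $n$.
\end{proof}

\begin{proposition}\label{prop-local}
For $v\nmid M$, the representation $\rho$ extends to an irreducible unitary generic representation $\pi_v$ of $G(\Q_v)$. There is a constant $\lambda_v$ of modulus one such that
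\[
Jf_W=\lambda_vf_{W^*},\qquad\gamma(\tfrac12,\pi_v\otimes\chi,\psi)=\lambda_v\gamma_v(\chi)
\]
for all smooth Whittaker functions $W$ of $\pi_v$ and all unitary $\chi$. If $v=p$, then $\pi_p$ is unramified, $\lambda_p=1$ and $L(s,\pi_p)=F_p(s)$.
\end{proposition}

\begin{proof}
Put $\rho'(g)=J\rho(\iota g)J$ for $g\in P'(\Q_v)$. By Lemma~\ref{lemma-J}, this is a unitary representation that agrees with $\rho$ on $B(\Q_v)$. Together they define a representation of the amalgam $P(\Q_v)*_{B(\Q_v)}P'(\Q_v)$. By a theorem of Tits \cite[Chapter~II, \S1.7]{Se}, $G(\Q_v)$ is the quotient of this amalgam by the single relation $(w_1w_2)^3=1$. With $\mathscr A=\rho(w_1)\rho'(w_2)$, we have $\mathscr A^3=\mathscr B_v$. Proposition~\ref{prop-braid} thus gives a projective representation of $G(\Q_v)$.

Conjugation by $w=w_1w_2$ carries the Levi subgroup $L=\GL_2\times\GL_1$ of $P$ to that of $P'$. Hence
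\[
\mathscr A\rho(g)\mathscr A^{-1}=\mu(g)\rho'(wgw^{-1})\qquad(g\in L)
\]
for a character $\mu$ of $L$. This character is trivial on $T$, and $L=T\cdot\SL_2$, so $\mu=1$. Taking $g=w_1$ gives $\mathscr A^3=1$. We therefore have a true representation $\pi_v$ of $G(\Q_v)$. It is strongly continuous, since a neighborhood of $1$ factors continuously into the torus and the root subgroups. It is irreducible because $\rho$ is. Moreover $J\pi_v(g)=\pi_v(\iota g)J$, since this holds on $P$ and $P'$.

The smooth vectors of $\pi_v$ are smooth functions on $P(\Q_v)$. Evaluation at $1$ is a nonzero Whittaker functional $l$, which is continuous at $v=\infty$ by Sobolev's lemma. The Whittaker function of a vector restricts on $P(\Q_v)$ to the vector itself. The functional $f\mapsto\overline{l(Jf)}$ is also a Whittaker functional. Uniqueness gives $Jf_W=\lambda_vf_{W^*}$, and $|\lambda_v|=1$ because $J^2=1$. Applying \eqref{defJ} to $f_W=J(Jf_W)$, we obtain
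\[
\gamma_v(\chi)\hat f_W(1,0,\chi)=\bar\lambda_v\int\overline{\hat f_{W^*}(1,x,\chi)}\,dx .
\]
Comparison with \eqref{lfe} gives the identity of $\gamma$-factors.

Finally, let $v=p$, and let $p^k$ be the conductor of $\pi_p$. Take $\chi=|\cdot|^{it}$. Then $E=F_p(s)/L(s,\pi_p)$ satisfies the hypothesis of Lemma~\ref{lemma-rigid} with $Y=p^k$. Hence $k=0$ and $E=1$. The $\epsilon$-factor of $\pi_p$ is then trivial, and so $\lambda_p=1$.
\end{proof}

\subsection{Conclusion of the proof}
We now argue as in \cite[\S13]{JPSS1} and \cite{CPS}. The constant $\lambda_\infty$ is harmless, for the same reason as the fixed scalar in \cite[\S4.2]{AK}.

Let $\A^M$ denote the ad\`eles away from the primes dividing $M$, and put $\pi^M=\bigotimes_{v\nmid M}\pi_v$. For $p\mid M$, let $f_p=\one_{\Z_p^\times}(c)\one_{\Z_p}(d)\xi_p(y)$. By \eqref{defJ},
\[
Jf_p(c,d,y)=\omega_p(c)\one_{\Z_p^\times}(c)\one_{\Z_p}(d)\xi_p(Ny).
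\]
Let $W_M$ and $W_M'$ be the functions on $\prod_{p\mid M}P(\Q_p)$ corresponding to $\bigotimes f_p$ and $\bigotimes Jf_p$. For some $k\geq1$, both are right invariant under the elements congruent to $1$ modulo $M^k$.

For a Whittaker function $W$ of $\pi^M$ and $g\in G(\A^M)$, put
\[
\Theta_W(g)=\sum_{\gamma\in U_2(\Q)\backslash\GL_2(\Q)}W_M(\gamma)W(\gamma g),
\]
and define $\Theta_W'$ in the same way using $W'_M$. By the gauge estimates of \cite{JPSS1}, these series converge absolutely and have moderate growth. Only terms with $c\neq0$ occur, since $c$ must be a unit at $2$.

For $p\nmid M$ we have $L(s,\pi_p)=F_p(s)$, so the normalized spherical Whittaker function of $\pi_p$ agrees with $f_p^0$ on $|c|=1$. Lemma~\ref{lemma-sum} therefore applies to the translates of $W$. Together with Proposition~\ref{prop-local}, it gives
\[
\overline{\Theta_W(g)}=\lambda_\infty\Theta'_{W^*}(\iota g).
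\]

Let $\Gamma(k)$ be the group of elements of $G(\Q)$ that are integral and congruent to $1$ modulo $M^k$ at the primes dividing $M$. The last identity shows that $\Theta_W$ is left invariant under both $\Gamma(k)\cap P$ and $\Gamma(k)\cap P'$. Every element of $\Gamma(2k)$ is a product of lower elementary matrices and an upper triangular matrix, all in $\Gamma(2k)$. Also $u_{31}(M^{2k}x)$ is the commutator of $u_{32}(M^k)$ and $u_{21}(M^kx)$. Hence $\Theta_W$ is invariant under $\Gamma(2k)$.

By weak approximation, $\Theta_W$ extends to a function on $G(\Q)\backslash G(\A)$ that is right invariant under the principal congruence subgroup of level $M^{2k}$ in $\prod_{p\mid M}G(\Z_p)$. When $W_\infty$ is $\mathrm O(3)$-finite, the extension is an automorphic form.

The map $W\mapsto\Theta_W$ is nonzero. Indeed, let $W$ be spherical at all primes. The Fourier coefficient of $\Theta_W$ along $U_P$ with frequency $(c,d)=(1,0)$, evaluated at $\diag(1,y,1)\in G(\R)$, is
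\[
|y|^{1/2}\sum_{n\neq0}a(|n|)|n|^{-1/2}f_{W_\infty}(1,0,ny).
\]
Its Mellin transform is a shift of $F$ times a local zeta integral, which is nonzero for suitable $W_\infty$. Passing to an irreducible quotient of the representation generated by such a form, we obtain an automorphic representation $\Pi$ with $\Pi_v\simeq\pi_v$ for all $v\nmid M$. Its central character is $\omega$.

We next show that $\Pi$ is cuspidal. The bound $a(p^j)\ll p^{j\varepsilon}$ implies that the Satake parameters at $p\nmid M$ have modulus at most one. Their product is $\omega_p(p)$, so they all have modulus one. If $\Pi$ were not cuspidal, it would be a constituent of a representation induced from cuspidal data on a proper Levi subgroup \cite{La}. These data would be unitary, and would include a character. The $L$-functions of unitary cuspidal representations do not vanish on $\Re(s)=1$ \cite{JS}. Some $F^\chi$ would then have a pole on that line, contrary to hypothesis.

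Let $N_\Pi$ be the conductor of $\Pi$, and put
\[
E(s)=F(s)\Big/\prod_pL(s,\Pi_p)=\prod_{p\mid M}\frac{F_p(s)}{L(s,\Pi_p)} .
\]
Each $\Pi_p$ is unitary and generic, so $\log E$ converges absolutely on the critical line. Divide the functional equation of $F$ by that of $\Pi$, and use Proposition~\ref{prop-local} at $\infty$. We find that $E/\bar E$ is a constant multiple of $(N_\Pi/N)^{it}$ on this line. Lemma~\ref{lemma-rigid} gives $E=1$ and $N_\Pi=N$. Strong multiplicity one shows that $\Pi$ is unique.

It remains to identify the gamma factors. Let $E_\infty(s)$ be the quotient of $\G_+(s)$ by $N^{s/2}L(s,\Pi_\infty)$. It is holomorphic and nonzero for $\Re(s)\geq\frac12$. By Proposition~\ref{prop-local}, it is a constant multiple of $\overline{E_\infty(1-\bar s)}$. It is therefore entire, without zeros, and of order at most one, so $E_\infty(s)=e^{c_1s+c_2}$. The symmetry forces $\Re(c_1)=0$. Stirling's formula gives $\arg E_\infty(s)=O(\log s)$ as $s\to+\infty$, so $c_1=0$. The same argument applies to $\G_-$ and $\Pi_\infty\otimes\operatorname{sgn}$. Theorem~\ref{mainthm} is proved.

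\end{document}
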